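\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newenvironment{pf}{\begin{proof}}{\end{proof}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathcal E}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Doubly warped Einstein metrics on spheres]{Finiteness and uniqueness theorems for doubly warped Einstein metrics on spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $p,q\ge2$, B\"ohm found infinitely many Einstein metrics on $S^{p+q+1}$ invariant under $SO(p+1)\times SO(q+1)$ when the dimension is at most $9$. We show that this range is sharp: in each dimension at least $10$ there are only finitely many. We then show that the round metric is the only one if the dimension is at least $31$, or if it is at least $12$ and $p,q\ge4$. Hence the spheres of dimension at least $10$, taken all together, carry only finitely many non-round Einstein metrics of this kind.
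\end{abstract}
\maketitle

\section{Introduction}

Einstein metrics on the sphere $S^{n+1}$, that is metrics satisfying
\begin{equation}\label{einstein}
\Ric(g)=n\,g,
\end{equation}
have been classified in the homogeneous case by Ziller \cite{Z}. Beyond that case there are many constructions but few classification results. The first inhomogeneous examples are invariant under the action of $SO(p+1)\times SO(q+1)$ on $S^{n+1}\subset\R^{p+1}\times\R^{q+1}$, where $n=p+q$. Such metrics are doubly warped products
\begin{equation}\label{metric}
g=dt^2+f_1(t)^2g_{S^p}+f_2(t)^2g_{S^q},\qquad 0\le t\le L.
\end{equation}
We write $\E(p,q)$ for the set of invariant solutions of \eqref{einstein} on $S^{n+1}$, up to equivariant isometry. If $p=1$ or $q=1$ it contains only the round metric \cite[Remark 5.4]{NW}, so we assume $p,q\ge2$.

\medskip

B\"ohm \cite{B1} proved in 1998 that $\E(p,q)$ is infinite when $n\le8$. Much more recently Nienhaus and Wink \cite{NW} found three non-round examples on $S^{10}$, Buttsworth and Hodgkinson \cite{BH} found one on $S^{12}$, and Wang \cite{Wa} found further ones on $S^{11}$, $S^{12}$ and $S^{13}$. The non-round examples known for $n\ge9$ have
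\begin{equation}\label{known}
(p,q)=(2,7),\ (3,6),\ (4,5),\ (2,8),\ (3,7),\ (2,9),\ (2,10),
\end{equation}
and Wang's numerical experiments suggest that there are no further examples. Nienhaus and Wink conjecture that only finitely many even-dimensional spheres carry a non-round Einstein metric of cohomogeneity one \cite[Conjecture B]{NW}. As far as we know, however, it has not been shown for any pair $p,q\ge2$ that $\E(p,q)$ is finite. In this paper we decide exactly when it is.

\medskip

Our first result holds in all dimensions. The action has two singular orbits, which are round spheres.

\begin{thm}\label{thm1}
Let $p,q\ge2$ and $r_0>0$. Only finitely many metrics in $\E(p,q)$ have a singular orbit of radius at least $r_0$.
\end{thm}

So there are no continuous families, and along an infinite sequence both singular orbits must shrink to points, as they do in B\"ohm's examples. Our main result is that this cannot happen in higher dimensions.

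\begin{thm}\label{thm2}
Let $p,q\ge2$ and $p+q\ge9$. Then $\E(p,q)$ is finite.
\end{thm}

Together with \cite{B1}, this says that $\E(p,q)$ is infinite if and only if $p+q\le8$. Next we show that for almost all pairs it is a single point.

\begin{thm}\label{thm3}
Let $p,q\ge2$. The round metric is the only element of $\E(p,q)$ in each of the following cases:
\begin{enumerate}
\item $p,q\ge4$ and $p+q\ge11$, or $p=q=5$;
\item $p+q\ge30$.
\end{enumerate}
\end{thm}

\begin{cor}
Up to isometry and scaling, the spheres of dimension at least $10$ carry in total only finitely many non-round Einstein metrics invariant under one of the groups $SO(p+1)\times SO(q+1)$ acting as above. None occurs in dimension at least $31$.
\end{cor}

This proves the statement of \cite[Conjecture B]{NW} for these actions, and in odd dimensions as well. We make no claim about other actions. Theorem \ref{thm3} confirms Wang's numerical picture for spheres except for the pairs
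\[
(2,q),\ 7\le q\le27;\qquad (3,q),\ 6\le q\le26;\qquad (4,5),\ (4,6),
\]
which include \eqref{known}. For these we prove finiteness but do not determine the number of metrics. In particular we do not reach the expected sharp bound $p+q\ge13$ in (2). None of the proofs uses a computer.

\medskip

The scheme behind Theorems \ref{thm1} and \ref{thm2} is that of Mramor \cite{M} for rotationally symmetric self shrinkers, where the use of the Poincar\'e map is credited to Angenent (see also \cite{MMM}). A blow-up argument controls the ways in which solutions can degenerate, and analyticity of a shooting map turns this control into finiteness. Pol\'a\v cik and Quittner \cite{PQ} used analyticity to a similar end for the semilinear heat equation. In our problem the blow-up limit is B\"ohm's Ricci-flat metric \cite{B2}, and it does not give a contradiction. Instead two shooting curves run into the same point, at which they are no longer known to be analytic. We show that for $n\ge9$ they are still quasi-analytic there, by adapting Ilyashenko's treatment of hyperbolic polycycles \cite{I,IY} to a saddle in dimension three.

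Theorem \ref{thm3} rests on a linear second order equation for one component of the curvature, to which we apply barriers. Barriers have been used for cohomogeneity one Einstein metrics in \cite{NW,C}. The idea of excluding solutions through a linear equation for a derived quantity appears in work of Bizo\'n and Wasserman \cite{BW} on the harmonic map flow.

\section{Background on doubly warped Einstein metrics}

In \eqref{metric} the factor $S^p$ collapses at $t=0$ and the factor $S^q$ collapses at $t=L$. The constant of an invariant Einstein metric is positive by Bochner's theorem, so \eqref{einstein} is only a normalization. In order to rescale we write $\Ric=n\lambda g$, with $\lambda=1$ unless stated otherwise. Put
\[
x=\frac{f_1'}{f_1},\quad y=\frac{f_2'}{f_2},\quad H=px+qy,\quad Y_1=\frac{p-1}{f_1^2},\quad Y_2=\frac{q-1}{f_2^2}.
\]
Then $Y_1'=-2xY_1$ and $Y_2'=-2yY_2$, and the Einstein equations are
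\begin{equation}\label{raw}
x'+Hx=Y_1-n\lambda,\qquad y'+Hy=Y_2-n\lambda,\qquad H'+px^2+qy^2=-n\lambda .
\end{equation}
Let $\Delta=x-y$ and $\Psi=\frac1n(f_2''/f_2-f_1''/f_1)$, so that $n\Psi$ is the difference of the two radial sectional curvatures. The last equation of \eqref{raw} gives the first two equations of
\begin{equation}\label{sys}
x'=-\lambda-x^2-q\Psi,\qquad y'=-\lambda-y^2+p\Psi,\qquad \Psi'=-H\Psi+\Delta(\lambda+xy).
\end{equation}
The other two equations of \eqref{raw} then read
\begin{equation}\label{Y}
\begin{aligned}
Y_1&=(p-1)x^2+qxy+(n-1)\lambda-q\Psi,\\
Y_2&=(q-1)y^2+pxy+(n-1)\lambda+p\Psi,
\end{aligned}
\end{equation}
and differentiating either of these gives the third equation of \eqref{sys}. By \eqref{Y} a trajectory of \eqref{sys} determines the metric. With $h=H/n$ and $\delta=\Delta/n$ we have $x=h+q\delta$, $y=h-p\delta$, and
\begin{equation}\label{hd}
\begin{gathered}
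h'=-(\lambda+h^2+pq\delta^2),\qquad \delta'=-(x+y)\delta-\Psi,\\
pY_1+qY_2=n(n-1)(\lambda+h^2)-npq\,\delta^2 .
\end{gathered}
\end{equation}
The system is unchanged by $(p,q,x,y,\Psi)\mapsto(q,p,y,x,-\Psi)$ and by $(t,x,y)\mapsto(L-t,-x,-y)$. Composing these symmetries exchanges the two ends, so every statement about $t=0$ has a counterpart at $t=L$. The solution $x=y=\cot t$, $\Psi=0$ is the singular \emph{cone solution}.

\medskip

For each $\mu>0$ there is a unique solution along which $S^p$ collapses smoothly at $t=0$ and $Y_2(0)=\mu$ \cite[Theorem 2.3]{B1}. It depends analytically on $(\mu,\lambda)$, including at $\lambda=0$. Indeed, with $x=1/t+tX$ and $y=tY$, the system \eqref{sys} becomes
\[
tX'=-3X-\lambda-q\Psi+\dots,\quad tY'=-Y-\lambda+p\Psi+\dots,\quad t\Psi'=Y+\lambda-p\Psi+\dots,
\]
where the dots are polynomials divisible by $t^2$. The linear part has eigenvalues $-3$, $0$ and $-(p+1)$, none of which is a positive integer. By the Briot--Bouquet theorem, each equilibrium of the system at $t=0$ is the initial value of a unique holomorphic solution, which depends holomorphically on the parameters. This is the geometric solution, since Einstein metrics are analytic. For $\lambda=1$ we find
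\begin{equation}\label{init}
x=\frac1t+O(t),\qquad y=\frac{\mu-n}{p+1}\,t+O(t^3),\qquad \Psi=\frac{\mu-q+1}{p(p+1)}+O(t^2).
\end{equation}
The value $\mu=q-1$ gives the round metric. The value $\mu=n$ gives the product metric on $S^{p+1}\times S^q$, for which $y\equiv0$.

Since $Y_1,Y_2>0$, equations \eqref{Y} and \eqref{hd} bound the solution as long as $h$ is bounded. As $h'\le-1$, it meets the plane $\{H=0\}$ transversally, at a point $\Gamma_1(\mu)$. Shooting backwards from the collapse of $S^q$, with $Y_1(L)=\mu$, defines $\Gamma_2(\mu)$ in the same way. The elements of $\E(p,q)$ correspond to the pairs $(\mu_1,\mu_2)$ with
\[
\Gamma_1(\mu_1)=\Gamma_2(\mu_2),
\]
and their singular orbits have radii $\sqrt{(q-1)/\mu_1}$ and $\sqrt{(p-1)/\mu_2}$.

\begin{lem}\label{imm}
The curves $\Gamma_1,\Gamma_2:(0,\infty)\to\{H=0\}$ are analytic immersions, and they do not pass through the origin.
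\end{lem}
\begin{pf}
Analyticity follows from transversality, and the origin lies on the cone solution. Write $z=(x,y,\Psi)$. If $\Gamma_1'(\mu)=0$, then $\partial_\mu z=cz'$ at one time for some constant $c$. Both sides solve the linearized system, so this holds at all times. By \eqref{init}, $\partial_\mu x$ is bounded near $t=0$ and $x'$ is not. So $c=0$, which contradicts $\partial_\mu\Psi(0)\ne0$.
\end{pf}

Finally we record the curvature identities that we need. Let
\[
E=1+xy,\qquad P=E-p\Psi,\qquad Q=E+q\Psi,\qquad W=f_1^{p+2}f_2^{q+2}.
\]
Then $P(0)=0$ and $Q(0)=n\Psi(0)$ by \eqref{init}, and \eqref{sys} can be written as
\begin{equation}\label{first}
x'=-Q-x\Delta,\qquad y'=-P+y\Delta,\qquad \Psi'=xP-yQ .
\end{equation}
Also $E'=-xP-yQ$. Therefore
\begin{equation}\label{PQ}
(f_1^{p+1}P)'=(p-1)f_1^{p+1}yQ,\qquad (f_2^{q+1}Q)'=(q-1)f_2^{q+1}xP .
\end{equation}
Differentiating $\Psi'=xP-yQ$ with these formulas gives
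\[
\Psi''=-xP\big((p+2)x+(q-2)y\big)+yQ\big((p-2)x+(q+2)y\big).
\]
Since $Q-P=n\Psi$, this is the linear equation
\begin{equation}\label{key}
\Psi''+(H+2x+2y)\Psi'+4nxy\,\Psi=0,\qquad\text{that is,}\qquad (W\Psi')'=-4nWxy\,\Psi .
\end{equation}

\section{Proof of Theorem \ref{thm1}}

Throughout this section $p,q\ge2$ are fixed. We first bound the singular orbits from above.

\begin{lem}\label{large}
Every non-round metric in $\E(p,q)$ has $\mu_1>n$ and $\mu_2>n$.
\end{lem}
\begin{pf}
Neither $x$ nor $y$ vanishes identically, so $\mu_1,\mu_2\ne n$. The zeros of $x$ are simple: at a double zero $Y_1=n$, and uniqueness for the equations of $(x,Y_1)$ would give $x\equiv0$. The same holds for $y$.

Suppose that $\mu_1<n$. As the metric is not round, $\Psi(0)\neq0$; let $\epsilon$ be its sign. Let $(0,t_1)$ be the maximal interval on which $x>0>y$. By \eqref{key}, $\epsilon\Psi$ and $\epsilon W\Psi'$ are positive and increasing there. Since $W\Psi'\to0$ at $L$, we have $t_1<L$.

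By \eqref{PQ}, $\epsilon P<0$ as long as $\epsilon Q>0$. At a first zero of $Q$ in $(0,t_1]$ we would have $\epsilon\Psi'=\epsilon xP\le0$. Hence $\epsilon P<0<\epsilon Q$ on $(0,t_1]$. For the same reason $y(t_1)\neq0$. So $x(t_1)=0$, and $-Q(t_1)=x'(t_1)<0$ gives $\epsilon=1$. Thus
\[
x(t_1)=0,\qquad H(t_1)<0,\qquad P(t_1)<0 .
\]

If also $\mu_2<n$, the same argument at the other end shows that $H>0$ at the last zero of $xy$. This is impossible, since $H$ decreases. So $\mu_2>n$, and $x,y<0$ after the last zero $t_2$ of $xy$. Integrating \eqref{PQ} backwards from $Q(L)=0<P(L)$ gives $P,Q>0$ on $[t_2,L)$. In particular $t_2>t_1$.

As $H(t_2)<0$, exactly one of $x,y$ changes sign at $t_2$. By symmetry we may assume it is $x$. Let $t_3\in[t_1,t_2)$ be the preceding zero of $xy$. Then $x>0>y$ on $(t_3,t_2)$, and $H<0$ forces $y<0$ on $[t_3,t_2]$. So $x(t_3)=0$ and $x'(t_3)>0>x'(t_2)$. At a zero of $x$ we have $x'=-1-q\Psi$ and $\Psi'=yx'$. Hence $\Psi(t_3)<0$, $\Psi'(t_3)<0$ and $\Psi'(t_2)>0$. But $xy<0$ on $(t_3,t_2)$, so \eqref{key} keeps $\Psi$ and $\Psi'$ negative up to $t_2$. This is a contradiction.
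\end{pf}

Next we blow up as $\mu\to\infty$. The following lemma is a case of B\"ohm's convergence theorem \cite{B1,B2}; see also \cite{NW}. We give the proof because Section 4 uses its details.

\begin{lem}\label{cone}
As $\mu\to\infty$, both $\Gamma_1(\mu)$ and $\Gamma_2(\mu)$ tend to the origin.
\end{lem}
\begin{pf}
After rescaling, the solution with parameter $\mu$ has $Y_2(0)=1$ and $\lambda=1/\mu$. Where $h>0$ we use the scale invariant quantities
\[
\xi=\lambda/h^2,\qquad U=(u_1,u_2)=(\delta/h,\ \Psi/h^2),
\]
and the time $\tau=-2\log h+\text{const}$. Then $d\xi/d\tau=\xi$ and $dU/d\tau=F(\xi,U)$, where, with $D=1+\xi+pqu_1^2$,
\[
F=\left(\frac{u_1}2-\frac{2u_1+(q-p)u_1^2+u_2}{2D},\ \ u_2+n\,\frac{u_1\big(1+\xi+(q-p)u_1-pqu_1^2\big)-u_2}{2D}\right).
\]
Note that $F(\xi,0)=0$. The linearization at the origin is
\begin{equation}\label{A}
A=\frac12\begin{pmatrix}-1&-1\\ n&2-n\end{pmatrix},\quad\text{with eigenvalues}\quad \frac{-(n-1)\pm\sqrt{(n-1)(n-9)}}4 .
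\end{equation}

Consider the limiting solution, with $\lambda=0$. By \eqref{hd} we have $pq\delta^2<(n-1)h^2$. So $h$ stays positive, the solution exists for all $t>0$, and $h\to0$. The quantities $Y_i/h^2$ are positive and bounded, and they are polynomials in $U$. By \eqref{Y} and \eqref{hd}, $U$ is bounded. Moreover
\[
\frac d{d\tau}\log\Big((Y_1/h^2)^p(Y_2/h^2)^q\Big)=\frac{npq\,u_1^2}{D}.
\]
On the $\omega$-limit set we therefore have $u_1\equiv0$, and hence $u_2\equiv0$. So $U\to0$.

The eigenvalues of $A$ have negative real part. We can thus choose a Hermitian norm on $\C^2$ and constants $r,c,C>0$ such that $F$ is holomorphic near $\{|\xi|\le r,\ |U|\le r\}$ and satisfies there
\begin{equation}\label{contract}
\re\langle F(\xi,U),U\rangle\le-c|U|^2,\qquad |F(\xi,U)-AU|\le C(|\xi|+|U|)|U| .
\end{equation}
Fix a level $h=h_*$ at which the limiting solution has $|U|<r/2$. Define $T$ by $\lambda=rh_*^2e^{-T}$, so that $T=\log\mu+\text{const}$. For large $T$ the solution crosses this level at $U=U_*(e^{-T})$, where $U_*$ is analytic near $0$. From then on it solves
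\begin{equation}\label{passage}
\frac{dU}{d\tau}=F(re^{\tau-T},U),\qquad U(0)=U_*(e^{-T}),\qquad 0\le\tau\le T .
\end{equation}
Let $\mathcal U(T)$ be its value at $\tau=T$. By \eqref{contract}, $|\mathcal U(T)|\le re^{-cT}$.

Now return to the normalization $\lambda=1$, in which $\tau=T$ is the fixed plane $h=r^{-1/2}$. Near the cone solution $U=0$, the flow from this plane to $\{H=0\}$ is an analytic map $\Phi$ with $\Phi(0)=0$. Hence
\begin{equation}\label{Gamma}
\Gamma_1(\mu)=\Phi(\mathcal U(T)),
\end{equation}
which tends to $0$. The same holds for $\Gamma_2$ by symmetry.
\end{pf}

We can now prove Theorem \ref{thm1}. Let
\[
\mathcal S=\{(\mu_1,\mu_2)\in[n,\infty)^2:\ \Gamma_1(\mu_1)=\Gamma_2(\mu_2)\}.
\]
This set is closed. By Lemma \ref{large} it parametrizes the non-round elements of $\E(p,q)$ and lies in $(n,\infty)^2$. By Lemmas \ref{imm} and \ref{cone}, if one coordinate stays bounded along a sequence in $\mathcal S$, then so does the other. It remains to show that $\mathcal S$ is discrete.

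Let $\mathcal S'$ be the closed set of non-isolated points of $\mathcal S$. Two immersed analytic arcs whose intersections accumulate at an interior point coincide near that point. So near each of its points $\mathcal S'$ is a graph over an open interval of the $\mu_1$-axis. The projection of $\mathcal S'$ to this axis is therefore open. It is also closed in $\R$, because $\mu_2$ is bounded when $\mu_1$ is. Since it is contained in $[n,\infty)$, it is empty. This proves the theorem.

\section{Proof of Theorem \ref{thm2}}

Throughout this section $n\ge9$, so that the eigenvalues \eqref{A} are real. We show that if the curves $\Gamma_1$ and $\Gamma_2$ meet infinitely often near the origin, then they share an arc.

An \emph{exponential polynomial} is a finite sum of terms $aT^me^{-\nu T}$, with $a,\nu\in\R$ and $m$ a nonnegative integer. A continuous function on a half-line has \emph{precision} $N$ if it differs from an exponential polynomial by $O(e^{-NT})$. It is \emph{expandable} if it has every precision. Sums and products of expandable functions are expandable. So is $\varphi(f)$, if $\varphi$ is analytic near $0$ and $f$ is expandable and decays exponentially.

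\begin{lem}\label{asym}
Let $B$ be a real matrix with real eigenvalues.
\begin{enumerate}
\item If $G$ and $w$ are expandable and $G$ decays exponentially, then every solution of $u'=(B+G)u+w$ is expandable.
\item If $\varphi$ is analytic and $\varphi(u)=O(|u|^2)$, then every exponentially decaying solution of $u'=Bu+\varphi(u)$ is expandable.
\end{enumerate}
\end{lem}
\begin{pf}
If $v$ is an exponential polynomial, so are all solutions of $u'=Bu+v$. If $v=O(e^{-N\tau})$, then variation of constants on each generalized eigenspace gives a solution which is $O(\tau^me^{-N\tau})$ for some $m$. Thus, if $u'-Bu$ has precision $N$, then $u$ has every smaller precision.

In (1), let $G=O(e^{-\gamma\tau})$ with $\gamma>0$. By Gronwall's inequality $u$ has some precision, possibly negative. If $u$ has precision $N$, then $Gu+w$ has precision $N+\gamma$, and so $u$ has precision $N+\gamma/2$. Now iterate. In (2), let $u=O(e^{-\gamma\tau})$. If $u$ has precision $N\ge\gamma$, then $\varphi(u)$ has precision $N+\gamma$, and we conclude in the same way.
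\end{pf}

For $a>1$ and $R\ge1$ put $\Omega(a,R)=\{T\in\C:\ \re T>R,\ |\im T|<(\re T)^a\}$.

\begin{lem}\label{regular}
The function $\mathcal U(T)$ is expandable. For large $R$ it extends holomorphically to $\Omega(2,R)$, where it tends to $0$ as $\re T\to\infty$.
\end{lem}
\begin{pf}
To obtain the expansion we cut the passage \eqref{passage} in half. For the first half, let $U(\tau;\varepsilon)$ solve $dU/d\tau=F(r\varepsilon e^\tau,U)$ with $U(0)=U_*(\varepsilon)$. By \eqref{contract} there is $\varepsilon_0>0$ such that $U(\tau;\cdot)$ is holomorphic and bounded by $r$ for $|\varepsilon|\le\varepsilon_0e^{-\tau}$. Write $U=\sum_j\varepsilon^jU_j(\tau)$. By Lemma \ref{asym}(2), $U_0$ is expandable. For $j\ge1$ we have
\[
U_j'=D_UF(0,U_0)\,U_j+w_j,
\]
where $w_j$ is a polynomial in $e^\tau,U_1,\dots,U_{j-1}$ whose coefficients are analytic functions of $U_0$. By Lemma \ref{asym}(1) and induction, every $U_j$ is expandable. Cauchy's estimates give
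\[
V(T):=U(T/2;e^{-T})=\sum_{j<N}e^{-jT}U_j(T/2)+O(e^{-NT/2}).
\]
So $V$ is expandable. Also $V=O(e^{-cT/2})$.

For the second half, let $M(s,v)$ be the value at $\tau=0$ of the solution of $dU/d\tau=F(re^\tau,U)$ with $U(-s)=v$. For $s\ge0$ it is holomorphic in $|v|<r$ and bounded by $r$, and
\[
\partial_sM=D_vM\cdot F(re^{-s},v).
\]
Since $F(\xi,0)=0$, the Taylor coefficients of $M$ in $v$ of degree less than $N$ satisfy a closed linear system, whose matrix is analytic in $e^{-s}$. At $s=\infty$ this matrix is triangular with respect to the degree, with diagonal blocks $M\mapsto D_vM\cdot Av$. Its eigenvalues are sums of eigenvalues of $A$, so they are real. By Lemma \ref{asym}(1) the Taylor coefficients are expandable in $s$. Now $\mathcal U(T)=M(T/2,V(T))$, and replacing $M$ by its Taylor polynomial causes an error $O(e^{-cNT/2})$. Hence $\mathcal U$ is expandable.

For the extension, fix a large real $s$ and let $T$ lie in the rectangle $|\re T-2s|<1$, $|\im T|<5s^2$. We solve \eqref{passage} along the polygonal path with vertices $0,\ s,\ T-s,\ T$. On the first leg \eqref{contract} gives $|U(s)|\le re^{-cs}$. The second leg has length at most $6s^2$, and on it $|\xi|\le re^{1-s}$. Because $A$ is a $2\times2$ matrix with real eigenvalues,
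\[
\|e^{zA}\|\le Cs^2\qquad\text{for } |\re z|\le1,\ |z|\le6s^2 .
\]
As long as $|U|\le e^{-cs/2}$ on this leg, \eqref{contract} gives $|F-AU|\le Ce^{-c's}|U|$, where $c'=\min(1,c/2)$. Variation of constants and Gronwall's inequality then yield
\[
|U|\le Cs^2e^{-cs}\exp(Cs^4e^{-c's})<\tfrac12e^{-cs/2}.
\]
So this bound holds on the whole second leg. On the third leg $|U|$ decreases again by \eqref{contract}. The final value is holomorphic in $T$, is bounded by $e^{-cs/2}$, and equals $\mathcal U(T)$ for real $T$. By the identity theorem the functions obtained from different $s$ agree. The rectangles cover $\Omega(2,R)$ for large $R$.
\end{pf}

The next lemma is the Phragm\'en--Lindel\"of argument of \cite{I}, in the form that we need.

\begin{lem}\label{PL}
Let $f$ be bounded and holomorphic on $\Omega(a,R)$.
\begin{enumerate}
\item If $f=O(e^{-NT})$ on the real axis for every $N$, then $f\equiv0$.
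\item Let $a=2$, and suppose that on the real axis $f$ is real, expandable and exponentially decaying. If $f\not\equiv0$, there are $\nu>0$ and a real polynomial $\Pi\ne0$ such that
\[
f(T)=\Pi(T)e^{-\nu T}(1+o(1))\qquad\text{as }\re T\to\infty\text{ in }\Omega(4/3,R).
\]
\end{enumerate}
\end{lem}
\begin{pf}
Fix $\theta\in(1/a,1)$ and put $\chi(T)=T-T^\theta$. Since $a\theta>1$, we have $\re\chi\le C_0$ on the boundary of $\Omega(a,R)$ for some constant $C_0$. Suppose that $f=O(e^{-NT})$ on the real axis, with $N>0$. Then $fe^{N\chi}$ is bounded on the real axis and at the boundary, and it grows at most exponentially. The upper and lower halves of the domain each lie in a quadrant, so $fe^{N\chi}$ is bounded by the Phragm\'en--Lindel\"of principle. Applying the principle again, now on the whole domain, gives
\begin{equation}\label{PLest}
|f(T)|\le\sup|f|\cdot e^{N(C_0-\re\chi(T))}.
\end{equation}
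In case (1), letting $N\to\infty$ shows that $f$ vanishes where $\re\chi>C_0$. So $f\equiv0$.

In case (2), part (1) shows that the expansion of $f$ has a first nonzero term $\Pi(T)e^{-\nu T}$, and $\nu>0$. Let $N=2\nu+2$, and let $f_N$ be an exponential polynomial with $f-f_N=O(e^{-NT})$ on the real axis. It is the sum of $\Pi e^{-\nu T}$ and terms with larger exponents, so it is bounded on $\Omega(2,R)$. Apply \eqref{PLest} to $f-f_N$ with $\theta=2/3$. In $\Omega(4/3,R)$ we have $\re\chi\ge\frac12\re T$ when $\re T$ is large. So $f-f_N=O(e^{-(\nu+1)\re T})$ there, and the claim follows.
\end{pf}

We also use Wilkie's theorem \cite{Wi} that the real field with the exponential function is o-minimal. It says that a subset of $\R$ defined by a first order formula in real constants, $+$, $\cdot$, $<$ and $\exp$ is a finite union of points and intervals.

\medskip

Suppose now that $\E(p,q)$ is infinite. Let $\alpha(T)$ and $\beta(S)$ be the plane curves $\Gamma_1$ and $\Gamma_2$, parametrized by $\log\mu+\text{const}$ as in \eqref{Gamma}. By Theorem \ref{thm1} there are $T_k,S_k\to\infty$ with $\alpha(T_k)=\beta(S_k)$. By \eqref{Gamma} and Lemma \ref{regular}, the components of $\alpha$ and $\beta$ satisfy the hypotheses of Lemma \ref{PL}(2). Neither curve is zero, so after a rotation of the plane we may assume that $\alpha_1\not\equiv0$ and $\beta_1\not\equiv0$. These two functions eventually have the same sign, which we may take to be positive. After enlarging $R$, Lemma \ref{PL}(2) gives $\nu_1,\nu_2>0$ such that, on $\Omega(4/3,R)$,
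\begin{equation}\label{logs}
-\log\alpha_1(T)=\nu_1T+O(\log|T|),\qquad -\log\beta_1(S)=\nu_2S+O(\log|S|).
\end{equation}
Here the logarithms are holomorphic, and real on the real axis.

For $T\in\Omega(5/4,R')$, with $R'$ large, the disc
\[
D_T=\{S:\ |S-\nu_1T/\nu_2|\le(\re T)^{1/2}\}
\]
lies in $\Omega(4/3,R)$. By \eqref{logs} and Rouch\'e's theorem it contains exactly one solution $S(T)$ of $\log\beta_1(S)=\log\alpha_1(T)$. The function $S(T)$ is holomorphic, and it is real for real $T$. Therefore
\[
f(T)=\alpha_2(T)-\beta_2(S(T))
\]
is bounded and holomorphic on $\Omega(5/4,R')$. We claim that it decays faster than every exponential on the real axis.

Fix $N$. Choose exponential polynomials $\tilde\alpha,\tilde\beta$ which approximate $\alpha(T)$ and $\beta(S)$ to within $e^{-NT}$ for all large real $T$ and all real $S\in D_T$. Consider the set of $T\geq R'$ for which some real $S\in D_T$ satisfies $|\tilde\alpha(T)-\tilde\beta(S)|\le2e^{-NT}$. By \eqref{logs} we have $S_k\in D_{T_k}$ for large $k$, so this set is unbounded. By Wilkie's theorem it contains a half-line. Thus for \emph{every} large real $T$ there is a real $S\in D_T$ with
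\[
|\alpha(T)-\beta(S)|\le4e^{-NT}.
\]
Lemma \ref{PL}(2) and Cauchy's estimates show that $\beta_1'/\beta_1\to-\nu_2$ on the real axis, and that $\beta_2'$ is bounded there. In particular $|\beta_1'|\ge e^{-2\nu_1T}$ on $D_T\cap\R$. Hence $|S-S(T)|\le4e^{(2\nu_1-N)T}$, and so $f(T)=O(e^{(2\nu_1-N)T})$. As $N$ is arbitrary, the claim follows.

By Lemma \ref{PL}(1), $f\equiv0$. So $\alpha(T)=\beta(S(T))$ for all large $T$, which gives a continuous family in $\E(p,q)$. This contradicts Theorem \ref{thm1}, and Theorem \ref{thm2} is proved.

\section{Proof of Theorem \ref{thm3}}

Throughout this section we fix a non-round metric in $\E(p,q)$. By Lemma \ref{large} and \eqref{init}, $\Psi(0)>0>\Psi(L)$. Let $t_0$ be the first zero of $\Psi$. It is simple by \eqref{key}. We will bound $h(t_0)$ from above, and then compare with the corresponding bound at the other end.

On $(0,t_0)$ put
\[
j=-\Psi'/\Psi,\qquad k=H-j=\Delta E/\Psi .
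\]
Then $k/h\to n$ as $t\to0$, and $k\to-\infty$ as $t\to t_0$. By \eqref{key},
\begin{equation}\label{j}
j'=j^2-(H+2x+2y)j+4nxy .
\end{equation}
Substituting $x=h+q\delta$ and $y=h-p\delta$ and using \eqref{hd}, we obtain
\begin{equation}\label{k}
-k'=k^2-(n-4)hk+n(1+h^2)+2(q-p)\delta(k+nh)-3npq\,\delta^2 .
\end{equation}
For a function $K(h)$ define
\[
\mathcal L[K]=(1+h^2)(K_h-n)-K^2+(n-4)hK .
\]
At a time when $k=K(h)$, the derivative of $k-K(h)$ is
\begin{equation}\label{contact}
\mathcal L[K]-2(q-p)\delta(K+nh)+pq\,\delta^2(3n+K_h).
\end{equation}
If this is positive at every such time, then the inequality $k>K(h)$ is preserved. The same is true if \eqref{contact} is nonnegative for all real $\delta$, since $K(h(t))$ is then a subsolution of the Riccati equation \eqref{k}. In either case $t_0$ cannot occur while $K$ is finite.

\begin{lem}\label{half}
In case (1) of Theorem \ref{thm3}, if $n\le29$, then $h(t_0)<0$.
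\end{lem}
\begin{pf}
For $h>0$ take $K=\kappa h-c/h$, with $0<\kappa<n$ and $0<c\le1$ chosen below. Then $k>K$ near $t=0$, and
\[
\mathcal L[K]=\big(\kappa(n-3-\kappa)-n\big)h^2+\big(\kappa-n+c(2\kappa+5-n)\big)+\frac{c(1-c)}{h^2}.
\]
Put $\eta=(p-q)^2/(pq)$, $a=n+\kappa$ and $b=3n+\kappa$. Minimizing \eqref{contact} over $\delta$, we see that it is nonnegative provided that $\mathcal L[K]\ge\eta J$, where
\[
J=\frac{(ah^2-c)^2}{bh^2+c}=\frac{a^2}bh^2-\frac{c(a^2+2ab)}{b^2}+\frac{c^2(a+b)^2}{b^2(bh^2+c)} .
\]

If $p=q=5$, take $\kappa=5$ and $c=1$. Then $\mathcal L[K]=0=\eta$.

If $n=11$, then $\eta\le9/28$. Taking $\kappa=5.6$ and $c=0.98$ gives
\[
\mathcal L[K]=2.44h^2-0.304+0.0196h^{-2}>2.3h^2-0.32+0.017h^{-2}\ge\tfrac9{28}J .
\]

If $12\le n\le29$, then $\eta\le(n-8)^2/(4(n-4))$. Take $\kappa=(3n-10)/4$ and $c=1$. Then
\[
\mathcal L[K]=\frac{3n^2-32n+20}{16}h^2+\frac{n-10}4,\qquad J\le\frac{(7n-10)^2}{4(15n-10)}h^2+1 .
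\]
We have $(n-10)/4\ge\eta$ because $n\ge12$. For the coefficients of $h^2$, put $m=n-12\in[0,17]$ and note that
\begin{multline*}
(3n^2-32n+20)(n-4)(15n-10)-(n-8)^2(7n-10)^2\\
=4864+13736m+2152m^2+42m^3-4m^4>0 .
\end{multline*}

In all cases $k>K$ while $h>0$, so $h(t_0)\le0$. Suppose that $h(t_0)=0$. Then $\delta(t_0)\ne0$, since we are not on the cone solution. As $t\to t_0$ we get $hk\to-1-pq\,\delta(t_0)^2<-c$, which contradicts $k>K$.
\end{pf}

When $p$ and $q$ are very different, we need some information on the sign and size of $\delta$.

\begin{lem}\label{signs}
On the part of $(0,t_0)$ where $H\ge0$ we have $y>0$ and $P>0$. Consequently
\begin{equation}\label{rho}
\delta=k\rho/n,\qquad\text{where}\quad 0<\rho=\Psi/E<1/p .
\end{equation}
On the part of $(0,t_0)$ where $H\le0$ we have $\delta<0$.
\end{lem}
\begin{pf}
Initially $y>0$. As long as $y$ and $\Psi$ are positive, \eqref{PQ} and $Q=P+n\Psi$ show that $P,Q>0$. Suppose that $y$ first vanishes at $t_*<t_0$, with $H(t_*)\ge0$. Then $x(t_*)\ge0$. Since $x'=-Q<0$ at any zero of $x$ in $(0,t_*]$, it follows that $x>0$ on $(0,t_*)$. So $\Psi'(t_*)<0$ by \eqref{key}, whereas $\Psi'(t_*)=xP\ge0$ by \eqref{first}. This proves the first claim. In particular $\delta<0$ when $H=0$, if this time precedes $t_0$. By \eqref{hd} we have $(f_1f_2\delta)'=-f_1f_2\Psi$, so $\delta$ then stays negative up to $t_0$.
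\end{pf}

From now on $n\ge30$, and we write $\sigma=\sqrt n\,h$.

\begin{lem}\label{small}
If $p\le q$, then $\sigma(t_0)<8/5$.
\end{lem}
\begin{pf}
Put $\kappa=3n/16$ and $b=n-\kappa$. We first show that $j<by$ as long as $\sigma\ge2.85$. This holds near $t=0$, because by \eqref{key} and \eqref{init},
\[
j/y\to4n/(p+3)\le4n/5<b .
\]
Consider a time at which $j=by$. Then $k=p\Delta+\kappa y$, that is $\Delta(1/\rho-p)=\kappa y$. By Lemma \ref{signs} we get $\Delta>0$ and $k>0$, and $P=\kappa yE/k$. Put $\Lambda=\kappa-25/13$. Using \eqref{first}, \eqref{j} and $4n/b=64/13$, we compute
\begin{align*}
\frac k{by}(by-j)'&=k\Big(k+3\Delta+4y-\tfrac{64}{13}(y+\Delta)\Big)-\kappa(1+y^2+y\Delta)\\
&=\kappa\Lambda y^2+\Big(p(\Lambda+1)+\kappa\big(p-\tfrac{38}{13}\big)\Big)y\Delta+p\big(p-\tfrac{25}{13}\big)\Delta^2-\kappa .
\end{align*}
Since $h=y+p\Delta/n$ and $\Lambda<\kappa$, we also have
\[
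\kappa\Lambda h^2\le\kappa\Lambda y^2+\tfrac38p\Lambda\,y\Delta+\tfrac9{256}p^2\Delta^2 .
\]
We compare the coefficients. For $\Delta^2$ we have $p-\frac{25}{13}\ge\frac p{26}>\frac{9p}{256}$. For $y\Delta$ the difference of the coefficients increases with $p$, and at $p=2$ it equals $\frac{17}{52}\Lambda+\frac{38}{169}>0$. Hence
\[
\frac k{by}(by-j)'\ge\kappa(\Lambda h^2-1),\qquad\text{where}\quad \Lambda h^2=\Big(\frac3{16}-\frac{25}{13n}\Big)\sigma^2\ge0.1233\,\sigma^2 .
\]
This is positive for $\sigma\ge2.85$, which proves the claim.

In particular $\sigma(t_0)<2.85$. At $\sigma=2.85$ we have $k>p\Delta+\kappa y$. As above this gives $\Delta>0$, and so $k>\kappa h>\sqrt n/2$.

For $h\ge0$, substituting \eqref{rho} in \eqref{k} gives
\[
-k'=n(1+h^2)+\Big(1+\frac{2(q-p)\rho-3pq\rho^2}n\Big)k^2-\big(n-4-2(q-p)\rho\big)hk .
\]
The coefficient of $k^2$ is at most $1+(q-p)^2/(3npq)\le7/6$. The coefficient of $-hk$ lies in $[0,n]$, since $\rho<1/2$ and $0\le q-p\le n-4$. Also $-h'\ge1+h^2$. So $z=k/\sqrt n$, as a function of $\sigma\geq0$, satisfies
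\[
\frac{dz}{d\sigma}\le1+\frac76z^2+\sigma z_-,\qquad z_-=\max(-z,0).
\]
For $z$ to fall from $1/2$ to $0$, the variable $\sigma$ must decrease by at least
\[
\int_0^{1/2}\frac{dz}{1+\frac76z^2}\ge\frac12-\frac7{144}>0.45 .
\]
So $z>0$ for $2.4\le\sigma\le2.85$. For $0\le\sigma\le2.4$ and $z\le0$ we have $dz/d\sigma\le(1+1.2|z|)^2$. For $z$ to fall from $0$ to $-\infty$, therefore, $\sigma$ must decrease by at least a further $5/6$. Thus $\sigma(t_0)\le2.4-5/6<8/5$.
\end{pf}

\begin{lem}\label{big}
If $p\ge q$, then $\sigma(t_0)<-8/5$.
\end{lem}
\begin{pf}
We use barriers $K=(n-4)h-(1+h^2)v(h)$ with $v>0$. For these,
\[
\frac{\mathcal L[K]}{1+h^2}=(n-6)hv-(1+h^2)(v_h+v^2)-4 .
\]

For $h\ge0$ take $v=\theta/(h+a)$, where $\theta=6/(n-8)$ and $a>0$ is defined by $9a^2=2\theta(1-\theta)$. Then $K_h>0$, and $k>K$ near $t=0$. When $k=K$, \eqref{rho} gives
\[
2(q-p)\delta(K+nh)=-\frac{2(p-q)\rho}n\,K(K+nh)\le2hK_-\le2h(1+h^2)v .
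\]
So \eqref{contact}, divided by $1+h^2$, is at least
\[
(n-8)hv-(1+h^2)(v_h+v^2)-4=\frac{2(h-a/2)^2+\theta(1-\theta)h^2}{(h+a)^2}>0 .
\]
Hence $h(t_0)<0$, and at $h=0$ we have
\begin{equation}\label{equator}
k>-\frac\theta a=-\sqrt{\frac{27}{n-14}}>-\frac6{25}\sqrt n .
\end{equation}

For $h\le0$ put $s=-\sigma$, and let $u(s)$ solve
\[
u_{ss}-su_s+\tfrac2{15}u=0,\qquad u(0)=1,\quad u_s(0)=-\tfrac6{25}.
\]
We have $(e^{-s^2/2}u_s)_s=-\frac2{15}e^{-s^2/2}u$. So as long as $u>0$, it is decreasing and $-u_s\le e^{s^2/2}(\frac6{25}+\frac2{15}s)$. Since $\int_0^{8/5}e^{s^2/2}ds<2.7$ and $e^{32/25}<3.6$, the total decrease of $u$ on $[0,8/5]$ is less than
\[
\tfrac6{25}\cdot2.7+\tfrac2{15}\cdot2.6<1 .
\]
Thus $V=-u_s/u$ is finite and positive on $[0,8/5]$, and $V_s=V^2+sV+\frac2{15}$.

Take $v=\sqrt n\,V(s)$. By \eqref{equator}, $k>K$ at $h=0$. For $0<s\le8/5$ we have $K_h>0$ and $K+nh<0$, and $\delta<0$ by Lemma \ref{signs}. As $p\ge q$, the two terms of \eqref{contact} that involve $\delta$ are nonnegative. Finally,
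\[
\frac{\mathcal L[K]}{1+h^2}\ge-(n-6)sV+n\Big(sV+\frac2{15}\Big)-4\ge6sV>0 .
\]
So $k>K$ up to and including $\sigma=-8/5$.
\end{pf}

We can now finish the proof of Theorem \ref{thm3}. Let $t_0'\ge t_0$ be the last zero of $\Psi$. Since $h$ decreases, $h(t_0')\le h(t_0)$. The lemmas above apply to $t_0'$ after exchanging the two ends, which exchanges $p$ and $q$ and changes the sign of $h$.

In case (1) with $n\le29$, Lemma \ref{half} applies at both ends and gives $h(t_0)<0<h(t_0')$. If $n\ge30$, we may assume that $p\le q$. Lemma \ref{small} at $t=0$ and Lemma \ref{big} at $t=L$ then give $\sigma(t_0)<8/5<\sigma(t_0')$. Each of these is a contradiction, so $\E(p,q)$ contains no non-round metric.

\end{document}
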